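# Finite-time blow-up in the fully parabolic Keller–Segel system with logarithmic sensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of $\tau u_t=\Delta u-\chi\nabla\cdot(\frac uv\nabla v)$, $v_t=\Delta v-v+u$ that blow up in finite time, in every dimension $n\ge3$. For small $\tau>0$ we cover the whole range $\chi>\frac n{n-2}$ conjectured by Fujie and Senba. For every $\tau>0$, including the standard value $\tau=1$, we cover $\chi>\frac{n+2}{n-2}$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain, and let $\chi,\tau>0$. We consider

$$
\tau u_t=\Delta u-\chi\nabla\cdot\Big(\frac uv\nabla v\Big),\qquad v_t=\Delta v-v+u,\qquad \partial_\nu u=\partial_\nu v=0\ \text{ on }\partial\Omega. \tag{1.1}
$$

Whether logarithmic sensitivity prevents blow-up in (1.1) is a long-standing question; see [10]. The best previous results are as follows.

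- For $\tau=1$ and $\chi<\sqrt{2/n}$, solutions are global (Winkler [14]) and bounded (Fujie [6]). Later improvements of this range are described in [11]. Global generalized solutions exist for $\chi<\sqrt8$ if $n=3$, and for $\chi<\frac n{n-2}$ if $n\ge4$ (Lankeit and Winkler [10]).
- Fujie and Senba [7] proved global boundedness for $\chi<\frac n{n-2}$ and sufficiently small $\tau$. They conjectured that finite-time blow-up is possible for $\chi>\frac n{n-2}$. This is still recorded as a conjecture in [11] (October 2026).
- For $\chi>\frac n{n-2}$, Winkler [15] found data whose solutions become arbitrarily large as $\tau\to0$. Fuest and Heihoff [5] proved an analogue for a model of urban crime. Neither result gives an unbounded solution for any fixed value of the small parameter.
- For the parabolic–elliptic simplification, Nagai and Senba [12] proved finite-time blow-up when $\chi>\frac{2n}{n-2}$.

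To our knowledge, no blow-up solution of (1.1) itself was known for any $n$, $\chi$ and $\tau$.

**Theorem 1.** *Let $n\ge3$ and $\chi>\frac n{n-2}$. There is $\tau_0=\tau_0(n,\chi)>0$ such that the following holds for $0<\tau<\tau_0$.*

*For every smooth bounded $\Omega$, every $x_0\in\Omega$, every $m>0$ and all sufficiently small $T>0$, there are data $u_0\ge0$, $v_0>0$ in $C^\infty(\overline\Omega)$ with $\int_\Omega u_0=m$ whose classical solution blows up at time $T$. More precisely, there are $a\in(0,n-2)$ and positive radial functions $U,V$ such that, locally uniformly in $y$ as $t\nearrow T$,*

$$
(T-t)^{1+a/2}u(x_0+\sqrt{T-t}\,y,t)\to U(y),\qquad (T-t)^{a/2}v(x_0+\sqrt{T-t}\,y,t)\to V(y).
$$

Put $p_S(n)=\frac{n+2}{n-2}$. Put $p_{JL}(n)=\infty$ for $n\le10$ and $p_{JL}(n)=1+\frac4{n-4-2\sqrt{n-1}}$ for $n\ge11$.

**Theorem 2.** *Let $n\ge3$ and $\chi>p_S(n)$, and let $\tau>0$ be arbitrary.*

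*(a) If $\chi<p_{JL}(n)$, which is no restriction for $n\le10$, the conclusion of Theorem 1 holds.*

*(b) If $\Omega$ is a ball, then with no upper bound on $\chi$ there are smooth data of any prescribed positive mass whose solution blows up in finite time.*

Theorem 1 proves the Fujie–Senba conjecture in the small-$\tau$ regime in which it arose. Theorem 2 gives blow-up for the standard system, for instance when $n=3$, $\tau=1$ and $\chi>5$. Its range of $\chi$ is larger than the one obtained in [12] for the simplified system. We make no claim when $\frac n{n-2}<\chi\le p_S(n)$ and $\tau$ is not small, nor about the stability of the blow-up.

**Method.** We start from the idea of [5, 15]: if the first equation relaxes quickly, then $u\approx K(t)v^\chi$, and $v$ solves a scalar superlinear heat equation. We make this reduction in similarity variables, where it can be corrected to an exact self-similar solution at a fixed $\tau>0$.

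For small $\tau$ we perturb the flat blow-up of the scalar equation, using a shooting argument of Ważewski type (Section 3). For general $\tau$ the reduction holds in a small core, which we match to the singular steady state (Section 4). Such matching was used in [2] for the semilinear heat equation and in [13] for the classical parabolic–elliptic Keller–Segel system. Section 5 transplants the profiles to bounded domains. It combines a finite-dimensional adjustment of the data, as in [1], with an inner–outer decomposition, as in [3].

Auxiliary notation introduced in Sections 3–5 is local to each section.

## 2. Self-similar profiles

Let $N=n-2$ and $d=N-a$. For $t<0$ and $r=|x|/\sqrt{|t|}$, set $u=|t|^{-1-a/2}U(r)$ and $v=|t|^{-a/2}V(r)$. This pair solves the equations in (1.1) on $\mathbb R^n$, without the term $-v$, if

$$
\begin{aligned}
&V''+\Big(\frac{n-1}r-\frac r2\Big)V'-\frac a2V+U=0,\\
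&U'-\chi\frac UVV'=\frac\tau2\big(rU-d\,r^{1-n}M\big),\qquad M(r)=\int_0^r\rho^{n-1}U\,d\rho .
\end{aligned}\tag{2.1}
$$

We take $V(0)=1$, $V'(0)=0$ and $U(0)>0$. The first equation is then equivalent to

$$
\frac{V'(r)}r=r^{-n}\int_0^r\rho^{n-1}\Big(\frac a2V+\frac\rho2V'-U\Big)d\rho .
$$

So (2.1) is a Volterra system, and the contraction principle gives a unique local solution. On compact intervals where $U,V>0$, the functions $U$, $V$ and $V'/r$ depend smoothly on $U(0)$ and the coefficients, also at $\tau=0$. By elliptic regularity, $U$ and $V$ are smooth as radial functions.

Write $s=\log r$ and $z=r^2$, and let a dot denote $d/ds$. Define

$$
G=-\frac{rV'}V,\qquad h=\frac UV,\qquad F=r\big(\log (UV^{-\chi})\big)'=\frac{\tau z}2\Big(1-\frac{dM}{r^nU}\Big).
$$

Thus $F$ measures the failure of the relation $U=KV^\chi$. From (2.1),

$$
\begin{aligned}
\dot G&=G(G-N)+\tfrac z2(G-a+2h),\\
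\dot h&=h\big(F-(\chi-1)G\big),\\
\dot F&=\tfrac{\tau z}2(F+a+2-\chi G)+F(\chi G-N-F).
\end{aligned}\tag{2.2}
$$

Since $\dot U=U(F-\chi G)$, the last equation integrates to

$$
e^{-\tau r^2/4}r^{N}UF=\frac\tau2\int_0^re^{-\tau\rho^2/4}\rho^{n-1}U\,(a+2-\chi G)\,d\rho. \tag{2.3}
$$

Call a solution of (2.1) a **profile** if $0<a<N$, if $U,V>0$ on $[0,\infty)$, and if $z(G-a)$, $zh$ and $F$ are bounded.

**Proposition 3.** *If $\chi>\frac n{n-2}$, a profile exists for all sufficiently small $\tau>0$.*

**Proposition 4.** *If $p_S(n)<\chi<p_{JL}(n)$, a profile exists for every $\tau>0$.*

**Proposition 5.** *Suppose a profile exists in dimension $k$, where $3\le k\le n$. Assume one of the following:*

- *$k=n$, $\Omega$ is smooth and bounded, $x_0\in\Omega$, and $\pi(x)=x-x_0$;*
- *$k<n$, $\Omega=B_R(0)$, and $\pi(x',x'')=(x',|x''|-\frac R2)$ for $(x',x'')\in\mathbb R^{k-1}\times\mathbb R^{n-k+1}$.*

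*Then for all small $T>0$, (1.1) has a classical solution $u\ge0$, $v>0$ on $[-T,0)$ with smooth initial data such that, for some $c>0$,*

$$
|t|^{1+a/2}u-cU\big(|\pi(x)|/\sqrt{|t|}\big)\to0,\qquad |t|^{a/2}v-cV\big(|\pi(x)|/\sqrt{|t|}\big)\to0
$$

*as $t\nearrow0$, uniformly where $|\pi(x)|/\sqrt{|t|}$ is bounded.*

**Proof of Theorems 1 and 2.** System (1.1) is invariant under time shifts and under $(u,v)\mapsto(\lambda u,\lambda v)$, so the mass can be prescribed. Theorems 1 and 2(a) therefore follow from the propositions with $k=n$.

For Theorem 2(b), let $k\ge3$ be the least integer with $\chi>p_S(k)$. Then $k\le n$. Either $k=3$ and $p_{JL}(k)=\infty$, or $\chi\le p_S(k-1)=1+\frac4{k-3}<p_{JL}(k)$. Apply Proposition 4 in dimension $k$, and then Proposition 5. ∎

From now on, put

$$
a_0=\frac2{\chi-1},\qquad d_0=N-a_0 .
$$

Then $\chi a_0=a_0+2$, and $\chi>\frac n{n-2}$ means exactly that $d_0>0$.

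## 3. Proof of Proposition 3

Let $\theta=\frac14\min\{1,d_0\}$. We shoot with two parameters $b$ and $\varepsilon$, setting

$$
a=\frac{2+\varepsilon}{\chi-1},\qquad U(0)=\frac a2+nab,
$$

where

$$
\tau^{3/4}\le b\le\tau^{\theta/2},\qquad 0\le\varepsilon\le2\varepsilon_*,\qquad \varepsilon_*=(a_0+2)\Big(4b+\frac\tau{2nb}\Big). \tag{3.1}
$$

Put $\beta=b/\tau$. Then $b$, $\varepsilon$ and $\beta^{-1}$ are $O(\tau^{\theta/2})$, so $0<a<N$ for small $\tau$. Also

$$
a+2-\chi G=\chi(a-G)-\varepsilon .
$$

Below, $o(1)$ refers to $\tau\to0$, uniformly in the parameters (3.1). We write $f\asymp g$ if $f/g$ lies between two positive constants. Define

$$
g=G/z,\qquad k=a-2h,\qquad J=z(G-k)/k .
$$

**Step 1: bounded $r$.** For $b=\tau=0$ and any $\varepsilon$, the solution is $V\equiv1$, $U\equiv a/2$. Substitution in the linearized equations shows that its $b$-derivative at $\varepsilon=0$ is

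$$
\partial_bV=-\tfrac12a_0z,\qquad \partial_bU=na_0-\tfrac14\chi a_0^2z .
$$

The Taylor remainder is $O(b^2+b\varepsilon+\tau)=o(b)$. Hence, uniformly for bounded $z$,

$$
g=a_0b+o(b),\qquad k=a_0b(z-2n)+o(b),\qquad \frac Fz=\frac{a_0+2}{2n}\,\tau+o(\tau). \tag{3.2}
$$

Fix $L=12n\chi$ and $z_1=3L$. Let $[z_1,z_e)$ be the maximal interval on which the solution exists and

$$
k>0,\qquad |J|<L,\qquad |F|<1 .
$$

By (3.2), $J=\frac{2nz}{z-2n}+o(1)$ on bounded parts of $[z_1,\infty)$. So $z_e\to\infty$ as $\tau\to0$. On $[z_1,z_e)$ we have $\frac k2\le G\le\frac{3k}2$. We shall find parameters with $z_e=\infty$.

**Step 2: estimates before the exit.** Put $\gamma=\frac\chi{\chi-1}$, so that $n-2\gamma=d_0$. Fix $R\ge1$. We claim that, uniformly for $z<\min\{z_e,R/\tau\}$,

$$
2h=\frac{a_0+o(1)}{1+bz},\qquad a-G=\frac{a_0+o(1)}{1+bz},\qquad 2U=\frac{a_0+o(1)}{(1+bz)^\gamma}, \tag{3.3}
$$

and that $F=o(k)$ on the part where $z\ge z_1$.

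Let $q=k/(2h)$, so that $2h=a/(1+q)$. Since $\dot k=2h((\chi-1)G-F)$,

$$
\frac d{ds}\log\frac q{bz}=\varepsilon+(2+\varepsilon)\frac Jz-\frac{aF}k. \tag{3.4}
$$

Work first on the maximal subinterval starting at $z_1$ on which $\int|F|k^{-1}\,ds\le1$. Constants may depend on $R$. As $\varepsilon|\log\tau|\to0$, (3.2) and (3.4) give $q\asymp bz$. Therefore

$$
h\asymp\frac1{1+bz},\qquad k\asymp\frac{bz}{1+bz},\qquad a-G=2h-\frac{kJ}z=2h\,(1+O(b)).
$$

Moreover $UV^{-\chi}\asymp1$, because its logarithm has $s$-derivative $F$. Since $U^{\chi-1}=h^\chi/(UV^{-\chi})$, we get $U\asymp(1+bz)^{-\gamma}$. The estimates for $h$, $a-G$ and $U$ also hold on $[0,z_1]$, by Step 1.

As $2\gamma+2\theta<n$, formula (2.3) now gives

$$
|F|\le C\tau z\big((1+bz)^{-\theta}+\varepsilon\big). \tag{3.5}
$$

Thus for $z\ge z_1$,

$$
|F|/k\le C\big(\beta^{-\theta}(\tau z)^{1-\theta}+\varepsilon\tau z+\beta^{-1}\big)=o(1),
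$$

and $\int|F|k^{-1}\,ds\le C(\beta^{-\theta}+\varepsilon+\beta^{-1}|\log\tau|)=o(1)$. So the subinterval is the whole interval, and $2UV^{-\chi}=a_0+o(1)$.

Integrating (3.4) from a large fixed $z_2$ gives $q/(bz)=1+O(1/z_2)+o(1)$ for $z\ge z_2$. For $z\le z_2$, both $q$ and $bz$ are $o(1)$. As $z_2$ is arbitrary, $1+q=(1+o(1))(1+bz)$. The claim follows.

Now let $1/\tau\le z<z_e$. Here $|a-G|\le2h+La/z$, and $h=O(1/\beta)$ at $z=1/\tau$. As long as $h$ is small we have $(\chi-1)G\ge\frac32$, hence $\dot h\le-h/2$. Consequently

$$
h\le C\beta^{-1}(\tau z)^{-1/4},\qquad |a-G|\le C\beta^{-1},\qquad k=a_0+o(1),\qquad \dot U<0 . \tag{3.6}
$$

Combining the two ranges, we have $|F|\le(\chi-1)k$ on $[z_1,z_e)$. On $[0,z_e)$ we have

$$
0<g\le Cb,\qquad V\le1,\qquad h\le C,\qquad |k|\le Cb(1+z),\qquad |F|\le C\tau z. \tag{3.7}
$$

If $z_e<\infty$, these estimates show that the solution continues past $z_e$ with $k(z_e)>0$. In that case $|J|=L$ or $|F|=1$ at $z_e$.

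**Step 3: exits are transversal.** From (2.2),

$$
\dot J=z\Big(\frac J2+\frac{G(G-N)-\dot k}k\Big)+J\Big(2-\frac{\dot k}k\Big).
$$

On $[z_1,z_e)$ we have $|G(G-N)|+|\dot k|\le\frac32Nk+\frac52N(\chi-1)k\le\frac L4k$. So at an exit with $J=\pm L$,

$$
\pm\dot J\ge\tfrac L4z-L\big(2+\tfrac L4\big)>0 .
$$

By Step 2, at exits with $F=\pm1$ we must have $\tau z_e\to\infty$. There (2.2) and (3.6) give $\pm\dot F=\frac{\tau z}2(1+o(1))+O(1)>0$.

**Step 4: the parameter $\varepsilon$.** The first equation of (2.2) reads $rg'+ng-zg^2-\frac z2g=h-\frac a2$. Differentiating it and using the second equation gives

$$
g''+\Big(\frac{n+1}r-\frac r2-2rg\Big)g'=\mathcal S,\qquad \mathcal S=\frac{hF}z+g\Big(2g+\frac{\chi-1}2k-\frac\varepsilon2\Big).
$$

Suppose $z_e=r_e^2<\infty$. Since $V'/V=-rg$,

$$
r_e^{n+1}e^{-z_e/4}V(r_e)^2g'(r_e)=\int_0^{r_e}r^{n+1}e^{-z/4}V^2\mathcal S\,dr .
$$

By (3.7), $|\mathcal S|\le Cb\varepsilon_*(1+z)$. By (3.2), for bounded $z$,

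$$
\mathcal S=\frac{a_0}2\Big(\frac{a_0+2}{2n}\tau+4a_0b^2+2b^2(z-2n)-b\varepsilon\Big)+o(b\varepsilon_*).
$$

The mean of $z$ for the weight $r^{n+1}e^{-z/4}dr$ on $(0,\infty)$ is $2n+4$. Dominated convergence therefore gives, with a constant $c>0$,

$$
r_e^{n+1}e^{-z_e/4}V(r_e)^2g'(r_e)=cb\big(\varepsilon_*-\varepsilon+o(\varepsilon_*)\big). \tag{3.8}
$$

On the other hand, $\dot g/g=G-n+\frac{k}{2G}J$, where $|G-n|<n$ and $\frac13\le\frac k{2G}\le1$. So $g'$ has the sign of $J$ when $|J|=L$. We conclude:

**(i)** *If $\varepsilon=0$, there is no exit with $J=-L$. If $\varepsilon=2\varepsilon_*$, there is no exit with $J=L$.*

At an exit with $|F|=1$ we have $z_e\ge1/\tau$ and $|\dot g|\le C$. The left side of (3.8) is then $o(\tau)$, hence $o(b\varepsilon_*)$. Thus

$$
\varepsilon=(1+o(1))\,\varepsilon_*\quad\text{at every exit with }|F|=1. \tag{3.9}
$$

**Step 5: the parameter $b$.** Consider an exit with $|F|=1$. Let $\langle\cdot\rangle$ be the mean over $(0,r_e)$ for the weight $e^{-\tau r^2/4}r^{n-1}U\,dr$. By (2.3), $F(r_e)$ has the sign of $\chi\langle a-G\rangle-\varepsilon$.

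Use the variable $\rho=\sqrt\tau\,r$, whose range exhausts $(0,\infty)$ as $\tau\to0$. By (3.3) and (3.6),

$$
\beta^\gamma U\to\tfrac{a_0}2\rho^{-2\gamma},\qquad \beta^\gamma U\le C\max\{\rho^{-2\gamma},1\},\qquad \beta(a-G)\to a_0\rho^{-2}.
$$

So the normalized weights converge, with an integrable majorant, to the probability density proportional to $\rho^{d_0-1}e^{-\rho^2/4}$. For this density the mean of $\rho^2$ is $2d_0$.

We also have $0<a-G\le C(\beta\rho^2)^{-\theta}$ for $\rho\le1$, and $|a-G|\le C/\beta$ for $\rho\ge1$. Since $2\theta<d_0$, this gives the first bound below. Fatou's lemma and Jensen's inequality give the second:

$$
\langle a-G\rangle\le C\beta^{-\theta},\qquad \liminf_{\tau\to0}\ \beta\chi\langle a-G\rangle\ge\frac{a_0+2}{2d_0}.
$$

If $b=\tau^{3/4}$, then (3.9) gives $\beta\varepsilon\to\frac{a_0+2}{2n}$. As $d_0<n$, we get $F(r_e)>0$. If $b=\tau^{\theta/2}$, then (3.9) gives $\varepsilon\ge b$, whereas $\beta^{-\theta}=o(b)$. So $F(r_e)<0$. We conclude:

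**(ii)** *If $b=\tau^{3/4}$, there is no exit with $F=-1$. If $b=\tau^{\theta/2}$, there is no exit with $F=1$.*

**Step 6: conclusion.** Fix a small $\tau$. Identify the set (3.1) with $[-1,1]^2$, using $\varepsilon/\varepsilon_*-1$ and an increasing affine function of $b$ as coordinates.

Suppose that $z_e<\infty$ for all parameters. By Step 3, the map $(J/L,F)|_{z=z_e}$ is continuous from $[-1,1]^2$ to its boundary. Brouwer's theorem gives a fixed point. It lies on the boundary, which contradicts (i) or (ii). Hence $z_e=\infty$ for some parameters.

For this solution we let constants depend on $\tau$. By (3.6), $a-G=2h+O(1/z)=O(z^{-1/4})$. The bounded function $f=F-\varepsilon$ therefore satisfies $\dot f=\frac{\tau z}2f+O(z^{3/4})$. Integrating from infinity with the factor $e^{-\tau z/4}$ gives $f=O(z^{-1/4})$. Then

$$
\frac d{ds}\log(zh)=f+(\chi-1)(a-G)
$$

is integrable at $s=\infty$. So $zh$ is bounded, and so is $z(a-G)=2zh-kJ$. The solution is a profile. ∎

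## 4. Proof of Proposition 4

In this section we abbreviate $a=a_0$ and $d=d_0$. We look for a profile whose exponent is $a+e$, with $e$ small.

Put $P=r^nU/M$ and $\xi=M/(r^NV)$. Then $zh=\xi P$ and $F=\frac{\tau z}{2P}(P-d+e)$. System (2.1) gives

$$
\begin{aligned}
\dot G&=G(G-N)+\xi P+\tfrac z2(G-a-e),\\
\dot P&=P(n-P-\chi G)+\tfrac{\tau z}2(P-d+e),\\
\dot\xi&=\xi(G+P-N).
\end{aligned}
$$

For $y=(G-a,\,P-d,\,\xi-a)$ this reads

$$
\dot y=Ay+Q(y)+zB(y-e\mathbf b), \tag{4.1}
$$

where $Q$ is homogeneous quadratic, $\mathbf b=(1,-1,0)$, and

$$
A=\begin{pmatrix}a-d&a&d\\-\chi d&-d&0\\a&a&0\end{pmatrix},\qquad B=\operatorname{diag}\Big(\frac12,\frac\tau2,0\Big).
$$

The characteristic polynomial of $A$ is $(X+d)(X^2+(d-a)X+2d)$. Put $\nu=\frac{d-a}2$. The condition $p_S<\chi<p_{JL}$ says exactly that $\nu>0$ and $\nu^2<2d$. So the eigenvalues of $A$ are $-d$, $\mu=-\nu+i\omega$ and $\bar\mu$, with $\omega>0$ and $\nu<d$.

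The linearization of (4.1) in $(y,e)$ is

$$
\dot y=(A+zB)y-ezB\mathbf b. \tag{4.2}
$$

### 4.1 Solutions near infinity

**Lemma 6.** *For some $s_0$ and all small $(e,\eta)$, (4.1) has a solution $y^{\rm out}=(e,-e,\eta)+Y$ on $[s_0,\infty)$ with $\|Y\|:=\sup z|Y|<\infty$. In this norm $Y$ depends smoothly on $(e,\eta)$, and $Y=0$ for $e=\eta=0$.*

*Proof.* Let $f=Ay+Q(y)$, and note that $f_3=(a+y_3)(Y_1+Y_2)$. With $z'=e^{2s'}$, we solve

$$
Y_i(s)=-\int_s^\infty \exp\big(-B_{ii}(z'-z)/2\big)f_i(s')\,ds',\qquad i=1,2,3 .
$$

For $i=1,2$ the kernel has integral at most $C/z$. So the right side is a continuous polynomial map of $(Y,e,\eta)$ into the space with norm $\|\cdot\|$. Its $Y$-derivative $\mathcal T$ at the origin satisfies

$$
\|(\mathcal TY)_{1,2}\|\le Ce^{-2s_0}\|Y\|,\qquad \|(\mathcal TY)_3\|\le C\|Y_{1,2}\| .
$$

Thus $\|\mathcal T^2\|<1$ for large $s_0$, and the implicit function theorem applies. ∎

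Let $D=\partial_\eta y^{\rm out}$ and $D_*=\partial_ey^{\rm out}$ at $e=\eta=0$. They solve (4.2) with $e=0$ and $e=1$ respectively, so they extend to all $s\in\mathbb R$. Both are bounded as $s\to\infty$, and $D=(0,0,1)+O(1/z)$.

### 4.2 Two nondegeneracy properties

Choose $E_0\ne0$ with $AE_0=\mu E_0$. Define

$$
\begin{aligned}
E&=r^\mu\sum_{j\ge0}E_jz^j,&&(\mu+2j-A)E_j=BE_{j-1},\\
E_*&=\sum_{j\ge1}\mathbf e_jz^j,&&(2j-A)\mathbf e_j=B\mathbf e_{j-1},\quad \mathbf e_0=-\mathbf b .
\end{aligned}
$$

The coefficients are $O(C^j/j!)$. The functions $E$ and $E_*$ solve (4.2) with $e=0$ and $e=1$ respectively.

**Lemma 7.** *$D$ is not $O(r^{-\nu})$ as $r\to0$.*

*Proof.* We construct a solution $\ell=r^d(-p,-am,dc)$ of the adjoint equation $\dot\ell=-(A+zB)^{\mathsf T}\ell$. That equation is equivalent to

$$
\dot p=-\big(a+\tfrac z2\big)p+\chi ad\,m+ad\,c,\qquad \dot c=p-dc,\qquad \dot m=dc-p-\tfrac{\tau z}2m .
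$$

Let $\kappa=\max\{1,\tau\}$. We seek

$$
(p,c,m)=e^{-\kappa z/4}\sum_{j\ge0}(p_j,c_j,m_j)z^j,\qquad (p_0,c_0,m_0)=(d,1,0).
$$

For $j\ge1$ and $q=2j$, the recursion is

$$
\begin{aligned}
(q+a)p_j-\chi ad\,m_j-ad\,c_j&=R_1:=\tfrac{\kappa-1}2p_{j-1},\\
(q+d)c_j-p_j&=R_2:=\tfrac\kappa2c_{j-1},\\
qm_j+p_j-dc_j&=R_3:=\tfrac{\kappa-\tau}2m_{j-1}.
\end{aligned}
$$

With $\Lambda=q^2+Nq+\chi ad$ and $\delta=\chi ad/q$, its solution is

$$
\begin{aligned}
\Lambda c_j&=R_1+(q+a+\delta)R_2+\delta R_3,\\
\Lambda p_j&=(q+d)(R_1+\delta R_3)+d(a+\delta)R_2,\\
\Lambda m_j&=-R_1+dR_2+(q+N)R_3 .
\end{aligned}
$$

The coefficients are $O(C^j/j!)$, so the series converges everywhere.

If $\tau\le1$, then $R_1=0$, and $p_j,c_j,m_j\ge0$ by induction. If $\tau\ge1$, then $R_3=0$, and $p_j,c_j\ge0$ by induction. In both cases $p,c>0$. Hence $\ell_3>0$ and $\dot\ell_3=-d\,\ell_1>0$.

For large $s$, the adjoint equation gives $\frac d{ds}|(\ell_1,\ell_2)|\le-|(\ell_1,\ell_2)|+C\ell_3$. Since $\ell_3$ is positive and increasing, $|(\ell_1,\ell_2)|\le C\ell_3$ for large $s$. Therefore the constant $\ell\cdot D=\ell_3(1+O(1/z))$ is nonzero.

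If $D$ were $O(r^{-\nu})$, this constant would be $O(r^{d-\nu})$ as $r\to0$, hence zero. ∎

**Lemma 8.** *$E_*$ is unbounded on $0<z<\infty$.*

*Proof.* The series $\Gamma(w)=\sum_{j\ge0}j!\,\mathbf e_jw^j$ converges near $0$. By the recursion,

$$
w(2-wB)\Gamma'=(A+wB)\Gamma+A\mathbf b. \tag{4.3}
$$

The finite singular points of this equation are $0$, $4$ and $4/\tau$. So $\Gamma$ continues analytically to $\mathbb C\setminus[0,\infty)$. For small $w>0$, termwise integration gives

$$
\Gamma(w)=\frac1w\int_0^\infty e^{-z/w}\big(E_*(z)-\mathbf b\big)\,dz .
$$

Suppose $E_*$ is bounded. Then this formula continues $\Gamma$ to $\operatorname{Re}w>0$, so $\Gamma$ is entire. It also shows that $\Gamma$ is bounded on $(0,\infty)$.

By (4.3), $|\Gamma'|\le C(1+|\Gamma|)/|w|$ for large $|w|$. So $\Gamma$ has polynomial growth and is a polynomial. Being bounded on $(0,\infty)$, it is constant. This contradicts $(2-A)\mathbf e_1=-B\mathbf b\ne0$. ∎

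By Lemma 7, the functions $\operatorname{Re}E$, $\operatorname{Im}E$ and $D$ form a basis of solutions of (4.2) with $e=0$. Hence

$$
D_*-E_*=\operatorname{Re}(c_*E)+\eta_*D \tag{4.4}
$$

for some $c_*\in\mathbb C$ and $\eta_*\in\mathbb R$. By Lemma 8, $c_*\neq0$.

### 4.3 Solutions near the origin

Let $y^{\rm in}$ come from the solution of (2.1) with $U(0)=\lambda^{-2}$ and exponent $a+e$, where $e=\lambda^\nu\hat e$.

**Lemma 9.** *There is $c_0\in\mathbb C\setminus\{0\}$ with the following property. As $\lambda\to0$, uniformly for bounded $\hat e$, the solution exists and is positive for $s\le s_0$, and*

$$
\lambda^{-\nu}y^{\rm in}(s_0)=\operatorname{Re}\big(c_0\lambda^{-i\omega}E(s_0)\big)+\hat eE_*(s_0)+o(1).
$$

*Proof.* The pair $(\lambda^2U(\lambda r),V(\lambda r))$ solves (2.1) with $\tau$ and the terms $\frac r2V'$, $\frac{a+e}2V$ multiplied by $\lambda^2$. It therefore converges on bounded intervals to $(\phi^\chi,\phi)$, where $\phi$ is the radial solution of

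$$
\Delta\phi+\phi^\chi=0,\qquad\phi(0)=1 .
$$

For $\chi>p_S$ it is classical [8] that $\phi>0$, that $r^a\phi\to(ad)^{1/(\chi-1)}$, and that $r(r^a\phi)'\to0$ as $r\to\infty$. Hence, for each fixed $s_1$,

$$
y^{\rm in}(s_1+\log\lambda)\to y^0(s_1),
$$

where $y^0$ is a nonzero solution of $\dot y=Ay+Q(y)$ with $y^0(+\infty)=0$.

For the limit pair, $M=-r^{n-1}\phi'$, so $y^0$ lies in the plane $y_1=y_3$. On this plane $A$ has the eigenvalues $\mu$ and $\bar\mu$. Let $l$ be the left $\mu$-eigenvector of $A$ with $l\cdot E_0=2$. Then $w=l\cdot y$ is a complex coordinate on the plane, and $\dot w=\mu w+O(|w|^2)$ along $y^0$. It follows that $y^0=O(e^{-\nu s})$ and that $e^{-\mu s}\,l\cdot y^0(s)\to c_0\ne0$ as $s\to\infty$.

Choose a norm on $\mathbb R^3$ for which $|e^{As}|\le e^{-\nu s}$ when $s\ge0$. Put

$$
m=\lambda^{-\nu}e^{\nu s}|y^{\rm in}|,\qquad \zeta=\lambda^{-\nu}e^{-\mu s}\,l\cdot y^{\rm in}.
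$$

For $s\le s_0$, (4.1) gives

$$
\max\{\dot m,|\dot\zeta|\}\le C\big(\lambda^\nu e^{-\nu s}m^2+z(m+1)\big). \tag{4.5}
$$

Fix $s_1\ge0$ and let $\lambda$ be small. At $s=s_1+\log\lambda$, the quantity $m$ is bounded independently of $s_1$. On $[s_1+\log\lambda,s_0]$ we have $\int\lambda^\nu e^{-\nu s}ds\le e^{-\nu s_1}/\nu$ and $\int z\,ds\le e^{2s_0}/2$.

For large $s_1$, Gronwall's inequality and a continuity argument give $m\le C$ on this interval, with $C$ independent of $s_1$. In particular $y^{\rm in}$ stays small, so $P>0$. The logarithmic derivatives of $U$ and $V$ stay bounded, so both functions exist and are positive up to $s_0$.

Integrating (4.5), we get

$$
|\zeta(s)-c_0\lambda^{-i\omega}|\le|e^{-\mu s_1}l\cdot y^0(s_1)-c_0|+Ce^{-\nu s_1}+Cz+o(1). \tag{4.6}
$$

Take any sequence $\lambda\to0$ along which $\lambda^{-i\omega}\to e^{i\vartheta}$ and $\hat e$ converges, to a limit again called $\hat e$. A subsequence of $\lambda^{-\nu}y^{\rm in}$ converges locally uniformly on $(-\infty,s_0]$ to a solution $\hat y=O(r^{-\nu})$ of (4.2) with parameter $\hat e$.

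By Lemma 7, $\hat y=\operatorname{Re}(cE)+\hat eE_*$, where $c=\lim_{s\to-\infty}e^{-\mu s}\,l\cdot\hat y$. In (4.6), let $\lambda\to0$, then $s_1\to\infty$, then $s\to-\infty$. This gives $c=c_0e^{i\vartheta}$, which proves the lemma. ∎

### 4.4 Matching

For $j\in\mathbb N$, put $\lambda=\exp(-(\vartheta+2\pi j)/\omega)$, $e=\lambda^\nu\hat e$ and $\eta=\lambda^\nu\hat\eta$. Consider the continuous maps

$$
(\vartheta,\hat e,\hat\eta)\mapsto\lambda^{-\nu}\big(y^{\rm in}-y^{\rm out}\big)(s_0)\in\mathbb R^3 .
$$

By Lemmas 6 and 9 and (4.4), they converge locally uniformly, as $j\to\infty$, to

$$
\operatorname{Re}\big((c_0e^{i\vartheta}-\hat ec_*)E(s_0)\big)-(\hat\eta+\hat e\eta_*)D(s_0).
$$

This map vanishes at $\vartheta=\arg(c_*/c_0)$, $\hat e=|c_0/c_*|$, $\hat\eta=-\hat e\eta_*$. The zero is nondegenerate, because $i\hat ec_*$ and $c_*$ are linearly independent over $\mathbb R$.

By stability of the Brouwer degree, for each large $j$ there are parameters near this zero with $y^{\rm in}(s_0)=y^{\rm out}(s_0)$. The resulting solution of (2.1) is global and positive. By Lemma 6, $z(G-a-e)$, $zh$ and $F$ are bounded. It is therefore a profile. ∎

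## 5. Proof of Proposition 5

### 5.1 A semilinear form of the system

Write $v=e^w$ and $u=he^w$. For $Z=(h,w)$, system (1.1) becomes

$$
Z_t=\mathcal LZ+\mathcal N(Z)+(h,-1),\qquad\partial_\nu Z=0, \tag{5.1}
$$

where $\mathcal LZ=(\tau^{-1}\Delta h,\ \Delta w+h)$ and

$$
\mathcal N(Z)=\Big(\frac{2-\chi}\tau\nabla h\cdot\nabla w-\frac{\chi-1+\tau}\tau\,h\big(\Delta w+|\nabla w|^2\big)-h^2,\ \ |\nabla w|^2\Big).
$$

Let $\mathcal L^0$ and $\mathcal N^0$ be the same operators on $\mathbb R^k$. The profile gives a solution $Z^*=(h^*,w^*)$ of $Z_t=\mathcal L^0Z+\mathcal N^0(Z)$ on $\mathbb R^k\times(-\infty,0)$. With $\varrho=(|t|+|x|^2)^{1/2}$, the definition of a profile and (2.2) give

$$
h^*+|\nabla w^*|^2+|\nabla^2w^*|\le C\varrho^{-2},\qquad|\nabla h^*|\le C\varrho^{-3},\qquad|w^*+a\log\varrho|\le C. \tag{5.2}
$$

Let $K$ be the derivative of $\mathcal N^0$ at $Z^*$.

On $\overline\Omega$ or on $\mathbb R^k$, and for $-1\le t<0$, define

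$$
|Z|_{0,t}=|t|\,\|h\|_\infty+|t|^{1/2}\|w\|_{C^1},\qquad |Z|_{1,t}=|Z|_{0,t}+|t|^{3/2}\|\nabla h\|_\infty+|t|\,\|\nabla^2w\|_\infty .
$$

Let $0<\sigma<\frac12$ and $0<T\le1$. Let $\mathcal X$ and $\mathcal Y$ be the spaces of continuous maps from $[-T,0)$ into $C^1\times C^2$ and $C^0\times C^1$ respectively, with finite norms

$$
\|Z\|_{\mathcal X}=\sup_t|t|^{-\sigma}|Z|_{1,t},\qquad\|f\|_{\mathcal Y}=\sup_t|t|^{1-\sigma}|f|_{0,t}.
$$

All constants below are independent of $T$.

### 5.2 Two linear problems

**Lemma 10.** *There are $\sigma\in(0,\frac12)$ and $R_0,C>0$ with the following property. To each $f\in\mathcal Y(\mathbb R^k)$ supported in a fixed ball one can assign, linearly, a mild solution $\Phi=\mathcal Gf$ of*

$$
\Phi_t=\mathcal L^0\Phi+K\Phi+f
$$

*such that $\|\Phi\|_{\mathcal X}\le C\|f\|_{\mathcal Y}$, and $\Phi(-T)$ is smooth and supported in $|x|\le R_0\sqrt T$.*

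*Proof.* Put $s=-\log|t|$, $s_0=-\log T$ and $y=x/\sqrt{|t|}$. As functions of $(y,s)$, define

$$
\hat\Phi=(|t|\Phi_1,\ |t|^{1/2}\nabla_x\Phi_2),\qquad \hat f=(|t|^2f_1,\ |t|^{3/2}\nabla_xf_2).
$$

For $j=0,1$, let $X_j$ be the space of pairs consisting of a function and a gradient field, both of class $C^j$ and vanishing at infinity together with their derivatives up to order $j$. Then $\|\hat f(s)\|_{X_0}\le Ce^{-\sigma s}\|f\|_{\mathcal Y}$.

The set $\mathcal D=\{(\varphi_1,\nabla\varphi_2):\varphi_i\in C_c^\infty\}$ is dense in $X_0$. Indeed, the potential of a field vanishing at infinity is $o(|y|)$, so it can be cut off and mollified.

In these variables the flow of $\mathcal L^0$ is a strongly continuous semigroup $S_0$ on $X_0$. The heat kernel formula gives $\|S_0(s)\|_{X_0\to X_0}\le Ce^{-s/2}$, the decay coming from the factors $|t|$ and $|t|^{1/2}$. For $0<s\le1$ it also gives

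$$
\|S_0(s)\|_{X_0\to X_1}\le Cs^{-1/2},\qquad\|S_0(s)\|_{X_1\to X_1}\le C, \tag{5.3}
$$

and it shows that $S_0(s)$ preserves pointwise bounds by $(1+|y|)^{-1}$, up to a constant.

The operator $K$ becomes an $s$-independent first-order operator $\hat K:X_1\to X_0$. By (5.2), its coefficients are $O((1+|y|)^{-1})$. The equation

$$
S(s)=S_0(s)+\int_0^sS_0(s-s')\hat KS(s')\,ds'
$$

defines a strongly continuous semigroup $S$ on $X_0$, which also satisfies (5.3).

The operator $S(1)-S_0(1)$ maps the unit ball of $X_0$ to a set that is bounded in $C^1$ and dominated by $C(1+|y|)^{-1}$. By the Arzelà–Ascoli theorem it is compact. So the spectrum of $S(1)$ outside the closed disc of radius $e^{-1/2}$ consists of isolated eigenvalues of finite algebraic multiplicity.

Choose $\sigma\in(0,\frac12)$ so that the circle of radius $e^{-\sigma}$ misses the spectrum. Let $\Pi$ be the spectral projection for the part outside this circle. It has finite rank, $S$ extends to a group on its range, and for some $\delta>0$ and all $s\geq0$,

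$$
\|S(s)(1-\Pi)\|\le Ce^{-(\sigma+\delta)s},\qquad\|S(-s)\Pi\|\le Ce^{(\sigma-\delta)s}.
$$

By density there is a linear map $I:\operatorname{ran}\Pi\to\mathcal D$ with $\Pi I=\mathrm{id}$. Take the initial value

$$
\hat\Phi(s_0)=-I\int_{s_0}^\infty S(s_0-s')\Pi\hat f(s')\,ds'.
$$

It lies in a fixed finite-dimensional subspace of $\mathcal D$, which determines $R_0$. Its norm is at most $Ce^{-\sigma s_0}\|f\|_{\mathcal Y}$. The corresponding solution is

$$
\hat\Phi(s)=S(s-s_0)(1-\Pi)\hat\Phi(s_0)+\int_{s_0}^sS(s-s')(1-\Pi)\hat f\,ds'-\int_s^\infty S(s-s')\Pi\hat f\,ds'.
$$

Thus $\|\hat\Phi(s)\|_{X_0}\le Ce^{-\sigma s}\|f\|_{\mathcal Y}$. Duhamel's formula on $[\max\{s_0,s-1\},s]$ and (5.3) give the same bound in $X_1$.

It remains to recover $\Phi_2$ from the field constructed as $\nabla\Phi_2$. Start from its compactly supported potential at $t=-T$, and solve the heat equation with the known source $\Phi_1+2\nabla w^*\cdot\nabla\Phi_2+f_2$. The gradient of this solution is the given field, since both satisfy the same Duhamel formula. The source is bounded by $C|t|^{\sigma-3/2}\|f\|_{\mathcal Y}$, so $\|\Phi_2\|_\infty\le C|t|^{\sigma-1/2}\|f\|_{\mathcal Y}$. ∎

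We fix this value of $\sigma$.

**Lemma 11.** *For $f\in\mathcal Y(\Omega)$, the mild solution $\Psi=\mathcal Hf$ of*

$$
\Psi_t=\mathcal L\Psi+f,\qquad\partial_\nu\Psi=0,\qquad\Psi(-T)=0
$$

*satisfies $\|\Psi\|_{\mathcal X}\le C\|f\|_{\mathcal Y}$.*

*Proof.* For bounded $t>0$ and $j\le2$, the Neumann heat kernel $H$ satisfies [4]

$$
|\nabla_x^jH(t,x,x')|\le Ct^{-(n+j)/2}e^{-c|x-x'|^2/t}.
$$

Since also $\int_\Omega H\,dx'=1$, we obtain for $j=0,1$ that

$$
\|e^{t\Delta}\varphi\|_{C^j}+t^{1/2}\|e^{t\Delta}\varphi\|_{C^{j+1}}\le C\|\varphi\|_{C^j}.
$$

For $p>1$ we have

$$
\int_{-T}^t|t'|^{-p}dt'\le C|t|^{1-p},\qquad \int_{-T}^t(t-t')^{-1/2}|t'|^{-p}dt'\le C|t|^{1/2-p}.
$$

Apply these bounds to $\Psi_1$ with $j=0$ and $p=2-\sigma$. Then apply them to $\Psi_2$, whose source is $\Psi_1+f_2$, with $j=1$ and $p=\frac32-\sigma$. ∎

### 5.3 Gluing

Choose cutoffs $0\le\zeta,\tilde\zeta\le1$ supported in a small ball around $0\in\mathbb R^k$, with $\zeta=1$ near $0$ and $\tilde\zeta=1$ near $\operatorname{supp}\zeta$. We identify functions supported in this ball with their pullbacks under $\pi$, which have compact support in $\Omega$.

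If $k<n$, we work with functions on $\Omega$ that are radial in $x''$. All our operations preserve this class. Pullback preserves scalar products of gradients, and it changes the Laplacian by the term $\frac{n-k}{|x''|}\partial_k$, whose coefficient is smooth on $\operatorname{supp}\tilde\zeta$. We call this the *drift term*. It is absent if $k=n$.

Given $\Psi\in\mathcal X(\Omega)$, put

$$
\Phi=\mathcal G\big(K(\tilde\zeta\Psi)\big),\qquad W=\zeta\Phi+\Psi,\qquad Z=\zeta Z^*+W .
$$

By (5.2), $K$ is bounded from $\mathcal X$ to $\mathcal Y$. So $\|\Phi\|_{\mathcal X}+\|W\|_{\mathcal X}\le C\|\Psi\|_{\mathcal X}$.

The function $Z$ solves (5.1) if $\Psi=\mathcal H(R_1+R_2+R_3+R_4)$, where

$$
\begin{aligned}
R_1&=\mathcal L\big(\zeta(Z^*+\Phi)\big)-\zeta\mathcal L^0(Z^*+\Phi)+(Z_1,-1),\\
R_2&=\mathcal N(\zeta Z^*)-\zeta\mathcal N^0(Z^*),\\
R_3&=\mathcal N'(\zeta Z^*)W-\zeta K(\Phi+\tilde\zeta\Psi),\\
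R_4&=\mathcal N(\zeta Z^*+W)-\mathcal N(\zeta Z^*)-\mathcal N'(\zeta Z^*)W .
\end{aligned}
$$

We estimate these terms using (5.2), which in particular gives $|\tilde\zeta Z^*|_{1,t}\le C$.

- The commutator in $R_1$ is a first-order operator with smooth coefficients. Hence $|R_1|_{0,t}\le C|t|^{-1/2}(1+|\Phi|_{1,t}+|\Psi|_{1,t})$.
- Near $\pi^{-1}(0)$ we have $\zeta=\tilde\zeta=1$, so only the drift term contributes to $R_2$ and $R_3$. It appears in their first components, as bounded multiples of $h^*\partial_kw^*$ and of $h^*\partial_kW_2+W_1\partial_kw^*$. Away from $\pi^{-1}(0)$, $\tilde\zeta Z^*$ is bounded in $C^1\times C^2$. So $R_2$ and $R_3$ obey the same bound as $R_1$.
- The term $R_4$ is quadratic and cubic in $W$. For bounded $|W|_{1,t}$ we have $|R_4|_{0,t}\le C|t|^{-1}|W|_{1,t}^2$, with the corresponding bound for differences.

The sum $R_1+R_2+R_3$ is affine in $\Psi$. Its constant part has norm $O(T^{1/2-\sigma})$ in $\mathcal Y$, and its linear part has norm $O(T^{1/2})$ from $\mathcal X$ to $\mathcal Y$. On the unit ball of $\mathcal X$, both the norm and the Lipschitz constant of $R_4$ are $O(T^\sigma)$. By Lemma 11, for small $T$ the contraction principle gives a fixed point $\Psi$ in the unit ball.

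The resulting $Z=(h,w)$ is a weak solution of (5.1), and it is continuous from $[-T,0)$ into $C^1\times C^2$. Its initial value $\zeta(Z^*+\Phi)(-T)$ is smooth and compactly supported in $\Omega$.

Parabolic $L^p$ estimates [9] show that $h$, $\nabla h$ and $\nabla w$ are Hölder continuous, locally in time. Schauder estimates, applied first to $w$ and then to $h$, show that $Z$ is classical. So $u=he^w$ and $v=e^w$ solve (1.1).

On the support of $\Phi(-T)$ we have $h^*(-T)\ge c/T$ and $|\Phi_1(-T)|\le CT^{\sigma-1}$. Hence $u(-T)\ge0$ for small $T$, and $u\ge0$ by the maximum principle.

Finally, subtract $\zeta$ times the equation for $w^*$ from the equation for $w$. By (5.2) and the bound on $\|W\|_{\mathcal X}$,

$$
\|\partial_tW_2\|_\infty\le C\big(|t|^{\sigma-1}+|t|^{-1/2}\big).
$$

The right side is integrable, so $W_2$ converges uniformly to a continuous function as $t\nearrow0$. This function has a single value $\log c$ on $\pi^{-1}(0)$, which is a point or one orbit of the rotations in $x''$. Also $|t|\,\|W_1\|_\infty\to0$. Near $\pi^{-1}(0)$,

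$$
v=e^{w^*}e^{W_2},\qquad u=(h^*+W_1)\,e^{w^*}e^{W_2}.
$$

The asserted limits follow. ∎
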